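\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\title[Large genus asymptotics of quantum volumes]
{Large genus asymptotics and zeros of the quantum volumes
of the Virasoro minimal string}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em 2020 Math. Subj. Class.} 14H10, 14H81 (Primary), 05A16, 30C15 (Secondary)}
\thanks{{\em Key words and phrases:} quantum volumes, kappa classes,
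topological recursion, large genus}

\begin{document}

\begin{abstract}
For the quantum volumes of the moduli spaces of curves, we prove the large
genus asymptotic formula predicted by Collier, Eberhardt, M\"uhlmann and
Rodriguez, including its constant factor. More generally, we determine the
asymptotics for every complex central charge $c$: the predicted formula holds
off the segment $[1,25]$, it acquires a second term inside the segment, and the
power of the genus changes at the two endpoints. Furthermore, we prove that the
zeros of the quantum volumes, as polynomials in $c$, accumulate exactly on
$[1,25]$, and we compute their limiting density.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Foreword}

Let $\Mb_{g,n}$ be the moduli stack of stable curves of genus $g$ with $n$
marked points, and put $\chi:=2g-2+n$. We write $\psi_i$ for the first Chern
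class of the $i$-th cotangent line bundle and
$\kappa_k:=\pi_*(\psi_{n+1}^{k+1})$, where $\pi:\Mb_{g,n+1}\to\Mb_{g,n}$ is the
forgetful map. Let $B_{2k}$ be the Bernoulli numbers.

\begin{definition}[\cite{CEMR}]\label{def:V}
The {\em quantum volume} with central charge $c\in\CC$ and momenta
$P=(P_1,\dots,P_n)\in\CC^n$ is
\[
V_{g,n}(c;P):=\int_{\Mb_{g,n}}\exp\Big(\frac{c-13}{24}\,\kappa_1
-\sum_{k\geq 1}\frac{B_{2k}}{2k\,(2k)!}\,\kappa_{2k}
+\sum_{i=1}^n P_i^2\psi_i\Big).
\]
\end{definition}

These polynomials were introduced by Collier, Eberhardt, M\"uhlmann and
Rodriguez as the amplitudes of the Virasoro minimal string. They are integrals
of Riemann--Roch type, in which the even kappa classes come from a Todd class.
After a rescaling, their limits as $c\to\infty$ are the Weil--Petersson volumes.
Every $c\in\CC$ can be written as
\[
c=13+6(b^2+b^{-2}),\qquad 0<|b|\leq 1,
\]
and $|b|=1$ if and only if $c\in[1,25]$. Put
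\[
A_b:=\frac{4\sqrt2\,b\sin(\pi b^2)}{1-b^4},\qquad
\Pi_b:=\prod_{i=1}^n\frac{\sqrt2\,\sinh(2\pi bP_i)}{P_i},\qquad
C_b:=\frac{\Pi_b}{2^{3/2}\pi^{5/2}\sqrt{1-b^4}},
\]
where the square root is the principal one, and where $A_b$ and $\Pi_b$ are
extended by continuity to $b^4=1$ and to $P_i=0$.

In Section 6 of \cite{CEMR}, an instanton computation in a double scaled matrix
integral leads to the prediction
\begin{equation}\label{conj}
V_{g,n}(c;P)\sim C_b\,A_b^{-\chi}\,\Gamma(\chi-\tfrac12),
\qquad g\to\infty,\quad 0<b<1.
\end{equation}
The case $b=1$ and the continuation to complex $c$ are also examined there by
heuristic and numerical methods. Formula \eqref{conj} deforms Zograf's
conjecture \cite{Z} for the Weil--Petersson volumes, which Mirzakhani and Zograf
\cite{MZ} proved up to a constant factor. For integrals of $\psi$-classes alone,
the large genus asymptotics is due to Aggarwal \cite{Ag}, and the subleading
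terms were found in \cite{EGGGL}. The general upper bound of Borot, Eynard and
Giacchetto \cite{BEG} applies to the quantum volumes, but it does not determine
the exponential rate. Our first result proves \eqref{conj} and gives the answer
for all the remaining values of $c$.

\begin{theorem*}[Theorem \ref{thm:main}]
Fix $n\geq0$ and $P\in\CC^n$, and let $g\to\infty$.
\begin{itemize}
\item[(i)] If $c\notin[1,25]$, then, locally uniformly in $b$ and $P$,
\[
V_{g,n}(c;P)=A_b^{-\chi}\,\Gamma(\chi-\tfrac12)\,\big(C_b+o(1)\big).
\]
\item[(ii)] If $1<c<25$, then
\[
V_{g,n}(c;P)=\Gamma(\chi-\tfrac12)
\Big(C_bA_b^{-\chi}+C_{1/b}A_{1/b}^{-\chi}+o\big(|A_b|^{-\chi}\big)\Big).
\]
\item[(iii)] If $c=1$ or $c=25$, then
\[
V_{g,n}(c;P)=A_b^{-\chi}\,\Gamma(\chi-\tfrac13)
\Big(\frac{\Pi_b}{2\pi\,(18\pi^2)^{1/3}\,\Gamma(2/3)}+o(1)\Big).
\]
\end{itemize}
\end{theorem*}

The spectral curve of the model has infinitely many saddle points, and when
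$b^2$ is real and irrational their actions come arbitrarily close to $0$. It is
part of the theorem that none of the further saddle points ever enters the
leading term. Our second result describes the zeros of $V_{g,n}(c;0)$, which is
a polynomial of degree $3g-3+n$ in $c$.

\begin{theorem*}[Theorem \ref{thm:zeros}]
Fix $n\geq0$. Every neighbourhood of $[1,25]$ in $\CC$ contains all the zeros of
$V_{g,n}(c;0)$ once $g$ is large enough. The normalized counting measures of the
zeros converge weakly to
\[
\frac1\pi\Big(1-\frac43\sum_{k\geq1}\big(\zeta(2k)-1\big)\cos 2k\vartheta\Big)
\,d\vartheta,\qquad c=13+12\cos\vartheta,\quad 0\leq\vartheta\leq\pi .
\]
\end{theorem*}

Since $\sum_k(\zeta(2k)-1)=3/4$, this density is positive except at the two
endpoints.

Both results are deduced from a formula for more general integrals of kappa
classes (Theorem \ref{thm:res}). It says that such an integral is approximately
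$\Gamma(\chi)$ times a residue in one variable. The proof starts with a change
of coordinate on the spectral curve, which replaces the kappa classes by a sum
over stable graphs. We show that the graphs with more than one vertex are
negligible. The remaining ones have so few edges that Aggarwal's theorem applies
to them, and their sum exponentiates. We treat only the leading term, and we
make no claim about Borel summability of the genus expansion.

\begin{remark}
For the Weil--Petersson volumes, a residue formula of the type of Theorem
\ref{thm:res} was proposed on physical grounds by Saad, Shenker and Stanford
\cite{SSS}. The change of coordinate is an instance of the action of the
Virasoro group on the Witten--Kontsevich tau-function, see for example
\cite{Al}. The random walk in the proof of Lemma \ref{le:U} is an idea of
Aggarwal \cite{Ag}. We run it once more only in order to get a rate of
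convergence.
\end{remark}

\subsection{Plan of the paper}

Section \ref{sec:graphs} contains the prerequisites: the graph sum and the
estimates for its vertices. In Section \ref{sec:res} we prove the residue
formula under a condition that we call admissibility. Section \ref{sec:vol} is
about the quantum volumes. We check admissibility for every central charge in
Subsection \ref{ssec:adm}, and we obtain the two main theorems in Subsections
\ref{ssec:main} and \ref{ssec:zeros}.

The number $n$ is fixed throughout. The letter $C$ without a subscript denotes
constants that do not depend on the genus, and $[x^j]F$ is the coefficient of
$x^j$ in a power series $F$.

\section{Kappa classes and stable graphs}\label{sec:graphs}

In Subsection \ref{ssec:I} we encode an integral of kappa and $\psi$-classes by
odd functions of one variable. In Subsection \ref{ssec:remove} we express it
through integrals of $\psi$-classes, which are estimated in Subsection
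\ref{ssec:psi}.

\subsection{Integrals associated to odd functions}\label{ssec:I}

Let $\mathcal B$ be the linear map on power series given by
$\mathcal B(u^k)=w^{2k+1}/(2k+1)!!$. We have
\begin{equation}\label{borel}
\mathcal B\big(e^{a^2u/2}\big)=\frac{\sinh(aw)}{a}.
\end{equation}

\begin{definition}
Let $\varphi=w^3/3+O(w^5)$ and $f_1,\dots,f_n$ be odd holomorphic germs at
$w=0$. Define numbers $t_k$ and series $F_i$ by
\[
\varphi=\mathcal B\Big(u\exp\Big(-\sum_{k\geq1}t_ku^k\Big)\Big),
\qquad f_i=\mathcal B(F_i),
\]
and put
\[
I_{g,n}(\varphi;f_1,\dots,f_n):=
\int_{\Mb_{g,n}}\exp\Big(\sum_{k\geq1}t_k\kappa_k\Big)\prod_{i=1}^nF_i(\psi_i).
\]
\end{definition}

On $\Mb_{g,1}$ we have $\kappa_k=\pi^*\kappa_k+\psi_1^k$ and $\pi_*\psi_1=2g-2$.
Hence
\begin{equation}\label{dilaton}
I_{g,1}(\varphi;\varphi)=(2g-2)\,I_{g,0}(\varphi),\qquad g\geq 2.
\end{equation}

\subsection{Removing the kappa classes}\label{ssec:remove}

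For odd positive integers $j_1,\dots,j_m$ put
\[
[j_1,\dots,j_m]_h:=\prod_{i=1}^m j_i!!\ \int_{\Mb_{h,m}}\prod_{i=1}^m\psi_i^{(j_i-1)/2}.
\]
This number vanishes unless $\sum_i j_i=3(2h-2+m)$. For a function $y$ of one
point we write $B^y:=dy\,dy'/(y-y')^2$, where $y'$ is the value of $y$ at a
second point. If $y$ and $z$ are two local coordinates, then $B^y-B^z$ is
holomorphic near the diagonal.

The Eynard--Orantin differentials \cite{EO} are defined by $\omega_{0,2}=B^w$ and
\[
\omega_{g,n}(w_1,J)=-\Res_{w=0}\frac{\int_{-w}^w\omega_{0,2}(w_1,\cdot)}{4\,d\varphi(w)}
\Big(\omega_{g-1,n+1}(w,-w,J)+\sum\omega_{g_1,n_1}(w,J_1)\,\omega_{g_2,n_2}(-w,J_2)\Big),
\]
where $J=\{w_2,\dots,w_n\}$ and the sum is over $g_1+g_2=g$ and
$J_1\sqcup J_2=J$, the factors of type $(0,1)$ being excluded. This recursion
involves only $d\varphi$, $\omega_{0,2}$ and the involution $w\mapsto-w$.
Therefore it can be solved in any odd coordinate. Besides $w$, we use the
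coordinate $\xi=w+O(w^3)$ for which $\varphi=\xi^3/3$. Let us expand
\[
B^w-B^\xi=\sum_{j,k\geq1}\gamma_{jk}\,d(\xi^j)\,d(\xi'^{\,k}),\qquad
f_i=\sum_{j\ \mathrm{odd}}f_{i,j}\,\xi^j .
\]

\begin{proposition}[\cite{E1,E2,DOSS}]\label{prop:graph}
Let $n\geq1$ and $\chi>0$. The residue of $\omega_{g,n}\prod_if_i(w_i)$ at
$w_1=\dots=w_n=0$ is equal to each side of the identity
\begin{equation}\label{graphsum}
I_{g,n}(\varphi;f_1,\dots,f_n)=\sum_G\frac1{|\Aut G|}\sum_{\mathbf j}
\prod_{v}[\mathbf j(v)]_{g_v}\prod_{\{e',e''\}}\gamma_{\mathbf j(e')\mathbf j(e'')}
\prod_{i=1}^nf_{i,\mathbf j(i)}.
\end{equation}
Here $G$ runs over the stable graphs of genus $g$ with $n$ numbered legs, and
$\mathbf j$ over the labellings of the half-edges (legs included) by odd positive
integers. The products are over the vertices, the edges and the legs. The genus
of a vertex $v$ is $g_v$, and $\mathbf j(v)$ is the list of labels at $v$.
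\end{proposition}

In the notation of the references, the left hand side is Eynard's formula
\cite{E1} for the spectral curve $(w^2/2,-\varphi'(w)/w,B^w)$. The right hand
side is the graph expansion of \cite{E2} and of \cite{DOSS}, Section 3, for the
curve $(\xi^2/2,-\xi,B^w)$. The latter expansion has no dilaton leaves, because
the second function is linear in $\xi$.

If $v$ has valence $m_v$, then we put $\chi_v:=2g_v-2+m_v$. We have
$\sum_v\chi_v=\chi$, so in every non-zero term of \eqref{graphsum} the labels add
up to $3\chi$.

\subsection{Estimates for the vertices}\label{ssec:psi}

In this subsection $m\geq1$, $\chi=2h-2+m>0$ and $\sum_ij_i=3\chi$.

\begin{theorem}[\cite{Ag}, Proposition 1.2 and Theorem 1.5]\label{thm:Ag}
The number
\[
\frac{24^h\,h!}{(6h+2m-5)!!}\,[j_1,\dots,j_m]_h
\]
lies between $0$ and $(3/2)^{m-1}$. It tends to $1$, uniformly in the labels, when
$h\to\infty$ and $m=o(\sqrt h)$.
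\end{theorem}

For $m=1$ this number is exactly $1$, since
$\int_{\Mb_{h,1}}\psi_1^{3h-2}=1/(24^hh!)$. Another normalization is better
suited to \eqref{graphsum}. Define $U=U_h(j_1,\dots,j_m)$ by
\begin{equation}\label{U}
[j_1,\dots,j_m]_h=\frac{2^m}{4\pi}\Big(\frac32\Big)^{\chi}\Gamma(\chi)\,U .
\end{equation}

\begin{lemma}\label{le:U}
a) We always have $0\leq U\leq C(3/2)^m$.

b) If $m\leq\log^3\chi$, then $U=1+O(\chi^{-1}\log^6\chi)$.
\end{lemma}

\begin{proof}
a) The number $U$ is obtained from the one in Theorem \ref{thm:Ag} by
multiplication by
\[
R=\frac{\sqrt\pi\,\Gamma(\chi+h+\frac12)}{3^h\,h!\,(3/2)^\chi\,\Gamma(\chi)}
=\frac{\sqrt\pi\,\Gamma(\chi+\frac12)}{(3/2)^\chi\,\Gamma(\chi)}\cdot
3^{-h}[x^h](1-x)^{-\chi-1/2}.
\]
By Cauchy's formula on $|x|=1/3$, the last factor is at most the mean value of
$|1-e^{i\alpha}/3|^{-\chi-1/2}$, which is $O((3/2)^\chi\chi^{-1/2})$. Thus $R$ is
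bounded, and a) follows. We also get that $U=O(1)$ when $m=O(\log^3\chi)$. If
$m=1$, then $U=R=1+O(1/\chi)$ by Stirling's formula.

b) Suppose that $2\leq m=O(\log^3\chi)$ and that $j_1$ is the smallest label. Put
$J=(j_2,\dots,j_m)$. The Virasoro constraints \cite{DVV,Ko} read
\begin{align*}
[j_1,J]_h={}&\sum_{i=2}^mj_i\,[j_1+j_i-3,J\setminus j_i]_h\\
&+\frac12\sum_{j'+j''=j_1-3}\Big([j',j'',J]_{h-1}
+\sum_{\substack{h'+h''=h\\ J'\sqcup J''=J}}[j',J']_{h'}[j'',J'']_{h''}\Big),
\end{align*}
where unstable brackets and brackets with a negative label are $0$. In the
normalization \eqref{U} this becomes
\begin{equation}\label{walk}
U_h(j_1,J)=\sum_{i=2}^m\frac{j_i}{3\chi-3}\,U_h(j_1+j_i-3,J\setminus j_i)
+\sum_{j'+j''=j_1-3}\frac{2}{3\chi-3}\,U_{h-1}(j',j'',J)+Q.
\end{equation}
Here $Q$ is a sum of terms $O(U'U''\,\Gamma(\chi')\Gamma(\chi'')/\Gamma(\chi))$
with $\chi'+\chi''=\chi-1$, and there is at most one term for each pair
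$(\chi',J')$.

We claim that $Q=O(m^2/\chi^2)$. We may assume that $\chi'\leq\chi''$. Suppose first
that $\chi'\leq\sqrt\chi$. Since $|J'|\leq\chi'+1$, there are at most
$m^{\chi'+1}$ choices for $J'$, and $U'\leq C^{\chi'}$. Furthermore, $U''=O(1)$
and the ratio of gamma functions is at most
$(\chi')^{\chi'-1}(2/\chi)^{\chi'+1}$. These terms add up to $O(m^2/\chi^2)$. If
$\chi'>\sqrt\chi$, then the ratio of gamma functions is at most
$2^{-\sqrt\chi}$, and by a) these terms add up to at most
$\chi C^m2^{-\sqrt\chi}$. This proves the claim.

If $j_1\geq3$, then the coefficients in the two sums of \eqref{walk} add up to
$1$, and those of the second sum add up to $(j_1-3)/(3\chi-3)\leq1/m$. If
$j_1=1$, then the second sum is empty, and the coefficients of the terms with
$j_i>1$ add up to $1+O(m/\chi)$. Therefore, up to an error $O(m/\chi)$, the number
$U$ is the expected value of $U$ after one step of a Markov chain. At each step
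$\chi$ drops by $1$, while $m$ increases by $1$ with probability at most $1/m$ and
decreases by $1$ otherwise. We stop the chain when $m=1$.

Put $\Psi(1)=0$ and $\Psi(m)=2^{m/2}$ for $m\geq2$. Each step multiplies the
expectation of $\Psi$ by at most
$\max\big(\frac{\sqrt2}2,\frac{\sqrt2}3+\frac{2}{3\sqrt2}\big)<0.95$. Start with
$m\leq\log^3\chi$ and make $T=\lceil20\log^3\chi\rceil$ steps. All the states
visited satisfy $m=O(\log^3\chi)$, so the accumulated error is
$O(\chi^{-1}\log^6\chi)$. The probability that the chain has not stopped is at
most $0.95^T2^{m/2}=O(1/\chi)$, and in that event $U=O(1)$. Otherwise the final
value of $U$ is $1+O(1/\chi)$.
\end{proof}

\section{The residue formula in large genus}\label{sec:res}

In this section we find the asymptotics of $I_{g,n}$ for a class of functions
$\varphi$ which is large enough to cover every central charge.

\subsection{Admissible functions}

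\begin{definition}
Let $D$ be a closed disc centered at $0$ and let $\varphi=w^3/3+O(w^5)$ be odd and
holomorphic near $D$. We say that $\varphi$ is {\em admissible on $D$} if
\begin{itemize}
\item[(i)] $\varphi$ has no zeros in $D\setminus\{0\}$;
\item[(ii)] the set $\cA\subset\partial D$ on which the restriction of $|\varphi|$
to $\partial D$ is minimal is finite, and it consists of critical points of
$\varphi$.
\end{itemize}
For $a\in\cA$ we define $r_a\geq2$ and $\mu_a\neq0$ by
\[
\frac{\varphi(w)}{\varphi(a)}=1-\mu_a\Big(1-\frac wa\Big)^{r_a}+O\big((w-a)^{r_a+1}\big),
\qquad\text{and we put}\quad \Theta:=\frac12\sum_{a\in\cA}\Big(1-\frac1{r_a}\Big).
\]
\end{definition}

Suppose that $\varphi$ is admissible on $D$ and that $f_1,\dots,f_n$ are odd and
holomorphic near $D$. By (i), the coordinate $\xi$ is holomorphic near $D$. Let
$\rho$ be the common value of $|\xi(a)|$ for $a\in\cA$, and put
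\[
x:=\xi/\rho,\qquad x_a:=\xi(a)/\rho,\qquad s_a:=(1-x/x_a)^{1/r_a}.
\]
From now on $\gamma_{jk}$ and $f_{i,j}$ denote the expansion coefficients with
respect to $x$ instead of $\xi$. This multiplies the right hand side of
\eqref{graphsum} by $\rho^{3\chi}$.

We will use the transfer theorem of Flajolet and Odlyzko (see \cite{FS}, Sections
VI.3 and VI.5). Let $\Delta$ be a disc $|x|<1+\eta$ from which we remove, for
each $a$, a narrow closed wedge with vertex $x_a$ around the outward ray. If $F$
is holomorphic on $\Delta$ and $|F|\leq\prod_a|x-x_a|^{-\alpha}$ with $\alpha>0$,
then $[x^j]F=O(j^{\alpha-1})$, with a constant that depends only on $\Delta$ and
$\alpha$. Recall also that $[x^j](1-x)^{-\alpha}\sim j^{\alpha-1}/\Gamma(\alpha)$.

\subsection{The residue formula}

\begin{theorem}\label{thm:res}
Under the above assumptions, as $g\to\infty$,
\[
I_{g,n}(\varphi;f_1,\dots,f_n)=\frac{\Gamma(\chi)}{4\pi}
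\bigg(\Res_{w=0}\frac{\prod_{i=1}^n2f_i(w)}{(2\varphi(w))^{\chi}}\frac{dw}{w}
+O\Big(\frac{\chi^{\Theta-2}\log^C\chi}{|2\varphi(a)|^{\chi}}\Big)\bigg),
\qquad a\in\cA .
\]
The estimate is uniform on compact continuous families of data $(\varphi,f_i)$
which are holomorphic on a fixed neighbourhood of $D$ and have the same $\cA$ and
the same $r_a$.
\end{theorem}

The proof uses two lemmas. The first one controls the edges in \eqref{graphsum}.
The second one discards the graphs that do not have one dominant vertex. We state
them, deduce the theorem, and return to their proofs in Subsections
\ref{sssec:edges} and \ref{sssec:defect}.

\begin{lemma}\label{le:edges}
a) The points $x_a$ are distinct, and the inverse function $w(x)$ is holomorphic
on a domain $\Delta$ as above. Near $x_a$ it is a holomorphic function of $s_a$,
and
\[
w/a=1-(3/\mu_a)^{1/r_a}s_a+O(s_a^2)
\]
for a value of the root with positive real part.

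b) We have $f_{i,j}=O(1/j)$.

c) The series $M(x):=2\sum_{j,k\ \mathrm{odd}}|\gamma_{jk}|\,x^{j+k}$ satisfies
\[
[x^j]M=O(1/j),\qquad M(x)\leq\Theta\log\frac1{1-x}+O(1)\quad(0\leq x<1).
\]
\end{lemma}

By \eqref{graphsum} and \eqref{U}, the number
$\widetilde I:=4\pi(2\rho^3/3)^\chi I_{g,n}/\Gamma(\chi)$ is given by
\begin{equation}\label{normsum}
\widetilde I=\sum_G\frac{4\pi}{|\Aut G|\,\Gamma(\chi)}\sum_{\mathbf j}
\prod_v\frac{\Gamma(\chi_v)\,U_{g_v}(\mathbf j(v))}{4\pi}
\prod_{\{e',e''\}}4\gamma_{\mathbf j(e')\mathbf j(e'')}
\prod_{i=1}^n2f_{i,\mathbf j(i)} .
\end{equation}
Let us call $\chi-\max_v\chi_v$ the {\em defect} of $G$.

\begin{lemma}\label{le:defect}
There is a constant $K$ such that the graphs of defect greater than $K$
contribute $O(\chi^{-2})$ to \eqref{normsum}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:res}]
By \eqref{dilaton}, the case $n=0$ follows from the case $n=1$, $f_1=\varphi$. So
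let $n\geq1$.

We begin with two bounds. All labels are at most $3\chi$. By Lemma
\ref{le:edges}, the absolute weights of a given edge or leg add up to
$O(\log\chi)$. Together with Lemma \ref{le:U} a), this gives, for a graph with $E$
edges,
\begin{equation}\label{crude}
\sum_{\mathbf j}\prod_vU_{g_v}(\mathbf j(v))\prod|4\gamma|\prod|2f|\leq\Lambda^{E+n},
\qquad \Lambda:=C\log\chi .
\end{equation}
Next, let $F(x)=1-\log(1-x)$ and $Y=e^{M}F^q$ for a fixed integer $q\geq0$. The
series $xM'$ and $xF'$ have bounded non-negative coefficients. Hence
$j[x^j]Y=[x^j](xY')\leq C\sum_{i\leq j}[x^i]Y\leq C\,Y(1-1/j)$ for $j\geq2$. By
Lemma \ref{le:edges} c),
\begin{equation}\label{local}
[x^j]\,e^{M}F^q=O(j^{\Theta-1}\log^qj).
\end{equation}

By Lemma \ref{le:defect} it is enough to consider the graphs of defect $k\leq K$.
For large $\chi$ such a graph has a unique vertex $v_0$ with $\chi_{v_0}=\chi-k$.
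Let $l$ be the number of loops at $v_0$. They contribute a factor $2^ll!$ to
$|\Aut G|$. If we erase these loops and forget the genus of $v_0$, then only a
bounded number of graphs can occur. By \eqref{crude}, the graphs with
$l>\log^2\chi$ contribute at most
\begin{equation}\label{tail}
\Lambda^C\sum_{l>\log^2\chi}\Lambda^l/l!=O(\chi^{-2}).
\end{equation}
If $l\leq\log^2\chi$, then Lemma \ref{le:U} b) applies to $v_0$.

Suppose that $1\leq k\leq K$. The labels at the vertices other than $v_0$ are
bounded. At $v_0$ there are $q\leq n+3K$ half-edges that do not belong to loops,
and such a half-edge with label $j$ carries a weight $O(1/j)$. The labels at
$v_0$ add up to $3(\chi-k)$, and $\Gamma(\chi-k)/\Gamma(\chi)=O(1/\chi)$.
Therefore, by \eqref{local}, these graphs contribute
\[
O\big(\chi^{-1}[x^{3(\chi-k)}]\,e^MF^{n+3K}\big)=O(\chi^{\Theta-2}\log^C\chi).
\]

Finally, suppose that $k=0$, so that $v_0$ is the only vertex. By Lemma
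\ref{le:U} b) and \eqref{local}, replacing $U$ with $1$ costs
$O(\chi^{\Theta-2}\log^C\chi)$. After that, \eqref{tail} allows us to extend the
sum to all $l\geq0$, and we obtain
\[
[x^{3\chi}]\ \exp\Big(2\sum_{j,k\ \mathrm{odd}}\gamma_{jk}x^{j+k}\Big)\prod_{i=1}^n2f_i .
\]
The number $\gamma_{jk}$ is the coefficient of $x^jx'^k$ in
$L(x,x')=\log\frac{w(x)-w(x')}{x-x'}$. Since $L(-x,-x')=L(x,x')$, we have
\[
2\sum_{j,k\ \mathrm{odd}}\gamma_{jk}x^{j+k}=L(x,x)-L(x,-x)
=\log\Big(\frac xw\frac{dw}{dx}\Big).
\]
It remains to use $2\varphi=2\rho^3x^3/3$, which gives $2\rho^3/3=|2\varphi(a)|$ and
\begin{equation}\label{rescoef}
\Res_{w=0}\frac{\prod_i2f_i}{(2\varphi)^\chi}\frac{dw}w
=\Big(\frac{2\rho^3}3\Big)^{-\chi}[x^{3\chi}]\ \frac xw\frac{dw}{dx}\prod_i2f_i .
\end{equation}
The data enter the argument only through the constants of Lemma \ref{le:edges}.
We will see that these are uniform in families.
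\end{proof}

\subsubsection{Proof of Lemma \ref{le:edges}}\label{sssec:edges}

a) Suppose that $|x|\leq1$ and that $x$ is not one of the $x_a$. The segment from
$0$ to $\rho x$ does not meet $\xi(\partial D)$, and $\xi$ has a single simple
zero in $D$. By the argument principle, $\xi$ takes the value $\rho x$ exactly
once in the interior of $D$, counting multiplicity. Hence $w(x)$ is holomorphic
near every such $x$.

Near $a\in\cA$ there is a local coordinate $y$ with $\xi/\xi(a)=1-y^{r_a}$. The
preimage of the radius ending at $\xi(a)$ consists there of $r_a$ arcs, which
leave $a$ at equal angles. Around each arc there is a small sector on which
$|\xi|<\rho$. These sectors do not meet $\partial D$, so no arc is tangent to
$\partial D$. Since $r_a\geq2$, the unit tangent vectors of the arcs add up to
$0$, and one of the arcs enters $D$. By uniqueness, $w(x)$ runs along this arc as
$x\to x_a$ radially. Thus, near $x_a$, the function $y(w(x))$ is equal to $s_a$
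times a root of unity. In particular $w(x)\to a$, so the $x_a$ are distinct. The
expansion of $w$ follows from $\varphi/\varphi(a)=(1-s_a^{r_a})^3$. The root has
positive real part because the arc enters $D$ transversally.

b) Let $\delta=\min_a1/r_a$. By a), we have
$df_i/dx=O(\prod_a|x-x_a|^{\delta-1})$ on $\Delta$. The transfer theorem gives
$f_{i,j}=O(j^{-1-\delta})$.

c) Let us first treat the model function $s=(1-x)^{1/r}$. Put
\[
L_r(x,x'):=\log\frac{r(s-s')}{x'-x}=\sum_{j,k\geq0}\ell^{(r)}_{jk}x^jx'^k,
\]
so that $B^s-B^x=\sum_{j,k\geq1}\ell^{(r)}_{jk}\,d(x^j)\,d(x'^k)$. A direct
computation gives
\[
(x\partial_x+x'\partial_{x'})L_r=\frac1r\sum_{i=1}^{r-1}\big(s^{-i}s'^{\,i-r}-1\big).
\]
Hence $\ell^{(r)}_{jk}\geq0$, and $L_r(x,x)=(1-\frac1r)\log\frac1{1-x}$. In
particular, $\sum_{j+k=m}\ell^{(r)}_{jk}\leq 1/m$. The functions $L_r(-x,-x)$ and
$L_r(x,-x)$ are bounded for $0\leq x<1$, so that
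\begin{equation}\label{model}
\sum_{j,k\ \mathrm{odd}}\ell^{(r)}_{jk}x^{j+k}
=\frac{L_r(x,x)+L_r(-x,-x)-2L_r(x,-x)}4
=\frac14\Big(1-\frac1r\Big)\log\frac1{1-x}+O(1).
\end{equation}

Now consider
\[
\Omega:=(B^w-B^x)-\sum_{a\in\cA}(B^{s_a}-B^x).
\]
We take $s_a$ as the local parameter at $x_a$, and $x$ as the local parameter at
the other points of the closed unit disc. In these parameters $\Omega$ is
holomorphic near every point of the closed bidisc. Off the diagonal, this is
because $w$, $x$ and the $s_a$ are injective on the closed disc. At a point
$(x,x)$ with $x$ different from all $x_a$, it is because all these functions are
local coordinates. At $(x_a,x_a)$ we write
$\Omega=(B^w-B^{s_a})-\sum_{a'\neq a}(B^{s_{a'}}-B^x)$ and use a).

By compactness, after shrinking $\Delta$, the function $\Omega/(dx\,dx')$ is
holomorphic on $\Delta\times\Delta$, and it is
$O(\prod_a|x-x_a|^{\delta-1}|x'-x_a|^{\delta-1})$ there. Applying the transfer
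theorem to one variable after the other, we get
\[
|\gamma_{jk}|\leq\sum_{a\in\cA}\ell^{(r_a)}_{jk}+C(jk)^{-1-\delta}.
\]
The sum of $(jk)^{-1-\delta}$ over $j+k=m$ is $O(m^{-1-\delta})$. Together with
\eqref{model}, this proves c).

In a family as in Theorem \ref{thm:res}, the points $x_a$, the coordinates $y$
and the local inverse functions vary continuously. Therefore the size of $\Delta$
and all the above constants can be chosen locally uniformly. \qed

\subsubsection{Proof of Lemma \ref{le:defect}}\label{sssec:defect}

Let $W_k$ be the sum of the absolute values of the terms of \eqref{normsum} of
defect $k\geq1$. We can only increase it by summing over the pairs $(G,v_0)$ with
$\chi_{v_0}=\chi-k$, with weights $1/|\Aut(G,v_0)|$. Let the other vertices be
$v_1,\dots,v_p$, and put $\chi_i=\chi_{v_i}$ and $m_i=m_{v_i}$. Then
\[
\sum_{i=1}^p\chi_i=k,\qquad \chi_i\leq\chi/2,\qquad m_i\leq\chi_i+2,\qquad
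m:=\sum_{i=1}^pm_i\leq3k .
\]
Let us number these vertices and the half-edges at each of them. The weight of a
numbered configuration is $1/(2^ll!\,p!\prod_im_i!)$, where $l$ is the number of
loops at $v_0$. Each of the $m$ half-edges is one of the $n$ legs, or is joined
to $v_0$, or is joined to another of these half-edges. A set with $i\leq m$
elements has at most $m^{i/2}$ perfect matchings, so there are at most
$(n+1+\sqrt m)^m$ possibilities. These data determine the graph, including the
genera, and the graph has at most $l+m$ edges. Put
$\lambda:=\Lambda(n+1+\sqrt{3k})$. By \eqref{crude},
\[
W_k\leq\Lambda^ne^\Lambda\sum_{p\geq1}\frac1{p!}\sum_{\chi_1,\dots,\chi_p}
\frac{\Gamma(\chi-k)}{\Gamma(\chi)}\prod_{i=1}^p
\Big(\Gamma(\chi_i)\sum_{m_i\leq\chi_i+2}\frac{\lambda^{m_i}}{m_i!}\Big).
\]
We have $\Gamma(j)\leq e(j/e)^j$. Furthermore,
$\chi!/(\chi-k)!\geq(\chi!)^{k/\chi}\geq(\chi/e)^k$, which gives
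$\Gamma(\chi-k)/\Gamma(\chi)\leq\chi(e/\chi)^k$. Therefore, for every $X>0$,
\begin{equation}\label{Wk}
W_k\leq\chi^CX^{-k}\exp\Big(\sum_{1\leq j\leq\min(k,\chi/2)}y_jX^j\Big),\qquad
y_j:=e\Big(\frac j\chi\Big)^j\sum_{i\leq j+2}\frac{\lambda^i}{i!}.
\end{equation}

Note that $\sqrt k\leq\lambda\leq C\sqrt k\log\chi$. For $0<\tau\leq1$, the sum in
the definition of $y_j$ is at most $\tau^{-j-2}e^{\tau\lambda}$. Let $\chi$ be
large. If $j\leq\chi^{9/10}$, then we take $\tau=\sqrt j/\lambda$ and get
\[
y_j\leq e^{1+\sqrt j}\lambda^2\Big(\frac{\lambda\sqrt j}{\chi}\Big)^j
\leq k\big(C\chi^{-1/20}\log^3\chi\big)^j\leq k\varepsilon^j,
\qquad\varepsilon:=\chi^{-1/25}.
\]
If $j>\chi^{9/10}$, then we take $\tau=1$ and get
$y_j\leq2^{-j}e^{1+\lambda}\leq(2/3)^j$.

For $k\leq\chi^{9/10}$, the choice $X=1/(2\varepsilon)$ in \eqref{Wk} gives
$W_k\leq\chi^C(2e\varepsilon)^k$. For $k>\chi^{9/10}$ we choose $X=5/4$. The sum in
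the exponent is then $o(k)$, so $W_k\leq\chi^C(5/6)^k$. Hence
$\sum_{k>K}W_k=O(\chi^{-2})$ if $K$ is large enough. \qed

\subsection{Asymptotics of the residue}

\begin{corollary}\label{cor:asym}
Suppose in addition that $r_a=r$ for all $a\in\cA$ and that $\Theta<2-1/r$. Then
\[
I_{g,n}(\varphi;f_1,\dots,f_n)=\frac{\Gamma(\chi-1/r)}{4\pi r\,\Gamma(1-1/r)}
\sum_{a\in\cA}(2\varphi(a))^{-\chi}
\Big(\mu_a^{-1/r}\prod_{i=1}^n2f_i(a)+o(1)\Big),
\]
with the roots of Lemma \ref{le:edges} a) and with the same uniformity as in
Theorem \ref{thm:res}.
\end{corollary}

\begin{proof}
By Lemma \ref{le:edges} a), near $x_a$ we have
\[
\frac xw\frac{dw}{dx}\prod_i2f_i=\frac1r\Big(\frac3{\mu_a}\Big)^{1/r}
\Big(1-\frac x{x_a}\Big)^{1/r-1}\Big(\prod_i2f_i(a)+O(s_a)\Big).
\]
By the transfer theorem, the coefficient of $x^{3\chi}$ in this function is
\[
\frac{\chi^{-1/r}}{r\,\Gamma(1-1/r)}\sum_{a\in\cA}x_a^{-3\chi}
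\Big(\mu_a^{-1/r}\prod_i2f_i(a)+o(1)\Big).
\]
We substitute this in \eqref{rescoef}, and use $2\rho^3x_a^3/3=2\varphi(a)$ and
$\Gamma(\chi)\chi^{-1/r}\sim\Gamma(\chi-1/r)$. The error in Theorem \ref{thm:res}
is of smaller order, because $\Theta-2<-1/r$.
\end{proof}

\section{Quantum volumes}\label{sec:vol}

Put $\beta:=b^2$ and
\[
\varphi_\beta(w):=\frac1{2\beta}\Big(\frac{\sin((1-\beta)w)}{1-\beta}
-\frac{\sin((1+\beta)w)}{1+\beta}\Big)
=\int_0^w\frac{\sin t\,\sin\beta t}{\beta}\,dt .
\]
This is an entire function of $(\beta,w)$, even in $\beta$. In Definition
\ref{def:V}, let us multiply each class of complex degree $k$ by $(2\beta)^k$.
Since $\log\frac{\sinh(u/2)}{u/2}=\sum_{k\geq1}\frac{B_{2k}u^{2k}}{2k(2k)!}$, the
new coefficients $t_k$ of the kappa classes satisfy
\[
u\exp\Big(-\sum_kt_ku^k\Big)=e^{-(1+\beta^2)u/2}\,\frac{\sinh\beta u}{\beta}
=\frac{e^{-(1-\beta)^2u/2}-e^{-(1+\beta)^2u/2}}{2\beta}.
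\]
Using \eqref{borel} and $2(3g-3+n)=3\chi-n$, we get
\begin{equation}\label{VI}
V_{g,n}(c;P)=(\sqrt2\,b)^{n-3\chi}\,I_{g,n}(\varphi_\beta;f_1,\dots,f_n),\qquad
f_i(w)=\frac{\sinh(2bP_iw)}{2bP_i}.
\end{equation}
We will also need the identities
\begin{equation}\label{values}
\varphi_\beta(\pi)=\frac{\sin\pi\beta}{\beta(1-\beta^2)}
=\pi\prod_{m\geq2}\Big(1-\frac{\beta^2}{m^2}\Big),\qquad
\varphi_\beta(w)=\beta^{-3}\varphi_{1/\beta}(\beta w).
\end{equation}

\subsection{Admissibility for every central charge}\label{ssec:adm}

\begin{proposition}\label{prop:adm}
If $|\beta|\leq1$, then $\varphi_\beta$ is admissible on the disc $|w|\leq\pi$, with
the following data.
\begin{itemize}
\item[(i)] If $|\beta|<1$, then $\cA=\{\pm\pi\}$, $r_a=2$ and
$\mu_{\pm\pi}=\pi^2(1-\beta^2)/2$.
\item[(ii)] If $|\beta|=1$ and $\beta\neq\pm1$, then
$\cA=\{\pm\pi,\pm\pi/\beta\}$, $r_a=2$, $\mu_{\pm\pi}=\pi^2(1-\beta^2)/2$ and
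$\mu_{\pm\pi/\beta}=\pi^2(1-\beta^{-2})/2$.
\item[(iii)] If $\beta=\pm1$, then $\cA=\{\pm\pi\}$, $r_a=3$ and
$\mu_{\pm\pi}=2\pi^2/3$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $p=w^2/\pi^2$ and $q=\beta^2w^2/\pi^2$. The partial fraction expansion of the
cotangent gives
\begin{equation}\label{H}
H:=\frac{\varphi_\beta(w)}{w\varphi_\beta'(w)}
=\frac{\beta w\cot\beta w-w\cot w}{(1-\beta^2)w^2}
=\frac2{\pi^2}\sum_{m\geq1}\frac{m^2}{(m^2-p)(m^2-q)},
\end{equation}
where the cases $\beta=0,\pm1$ are understood as limits.

Let us first prove that there are no zeros. Multiplying \eqref{H} by the product
expansion of $\varphi_\beta'(w)/w^2$, we get
\[
\frac{\varphi_\beta(w)}{w^3}=\frac2{\pi^2}
\prod_{m\geq2}\Big(1-\frac p{m^2}\Big)\Big(1-\frac q{m^2}\Big)\cdot
\Big(1+\sum_{m\geq2}m^2\,\frac{1-p}{m^2-p}\cdot\frac{1-q}{m^2-q}\Big).
\]
If $|p|\leq1$, then $(1-p)/(m^2-p)$ lies in the disc with diameter
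$[0,2/(m^2+1)]$. So its real part is non-negative and its imaginary part is at
most $m^{-2}$ in absolute value. The same holds for $q$. Hence the real part of
the last factor is at least $1-\sum_{m\geq2}m^{-2}>0$. This proves that
$\varphi_\beta(w)\neq0$ for $0<|w|\leq\pi$ and $|\beta|\leq1$.

Next, suppose that $|\beta|=1$. Since $\varphi_{-\beta}=\varphi_\beta$, we may
assume that $\beta=e^{i\theta}$ with $|\theta|\leq\pi/2$. Let $w=\pi e^{i\alpha}$
and $\sigma=2\alpha+\theta$, so that $p=e^{i(\sigma-\theta)}$ and
$q=e^{i(\sigma+\theta)}$. The function $\log|\varphi_\beta(w)|$ is smooth and
$2\pi$-periodic in $\sigma$. If $\cos\sigma\neq\cos\theta$, then its derivative in
$\alpha$ is $\operatorname{Im}H/|H|^2$, and \eqref{H} gives
\[
\operatorname{Im}H=\frac{4\sin\sigma}{\pi^2}
\bigg(\frac1{4(\cos\theta-\cos\sigma)}
+\sum_{m\geq2}\frac{m^2(m^2\cos\theta-\cos\sigma)}{|m^2-p|^2\,|m^2-q|^2}\bigg).
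\]
If $\cos\sigma<\cos\theta$, then every term in the parentheses is positive. If
$\cos\sigma>\cos\theta$, then the first term is at most $-1/4$, because
$\cos\theta\geq0$. The sum of the other terms is then at most
\[
\sum_{m\geq2}\frac{m^2}{(m^2-1)^3}\leq\Big(\frac43\Big)^3(\zeta(4)-1)<\frac15 .
\]
Therefore the derivative has the sign of $\sin\sigma\,(\cos\theta-\cos\sigma)$. It
is odd in $\sigma$, since $\sigma\mapsto-\sigma$ conjugates $H$. It follows that
$|\varphi_\beta|$ is even in $\sigma$, strictly decreasing on $[0,|\theta|]$ and
strictly increasing on $[|\theta|,\pi]$. Its minimum is attained exactly when
$p=1$ or $q=1$, that is, at $w=\pm\pi$ and $w=\pm\pi/\beta$.

Now fix $w\neq\pm\pi$ with $|w|=\pi$. The function
$\beta\mapsto\varphi_\beta(\pi)/\varphi_\beta(w)$ is holomorphic near the closed
unit disc. By the previous step, its modulus is at most $1$ on the unit circle and
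less than $1$ at $\beta=1$. By the maximum principle, the modulus is less than $1$
for all $|\beta|<1$. This determines $\cA$ in all three cases.

Finally, the points of $\cA$ are zeros of
$\varphi_\beta'(w)=\beta^{-1}\sin w\sin\beta w$. The numbers $r_a$ and $\mu_a$ are
read off from this formula and from \eqref{values}.
\end{proof}

\subsection{Asymptotics of the quantum volumes}\label{ssec:main}

\begin{theorem}\label{thm:main}
Fix $n\geq0$ and $P\in\CC^n$. Let $c=13+6(b^2+b^{-2})$ with $0<|b|\leq1$, and let
$g\to\infty$.
\begin{itemize}
\item[(i)] If $|b|<1$, then
$V_{g,n}(c;P)=A_b^{-\chi}\Gamma(\chi-\frac12)(C_b+o(1))$, locally uniformly in $b$
and $P$.
\item[(ii)] If $|b|=1$ and $b^4\neq1$, then
\[
V_{g,n}(c;P)=\Gamma(\chi-\tfrac12)
\Big(C_bA_b^{-\chi}+C_{1/b}A_{1/b}^{-\chi}+o\big(|A_b|^{-\chi}\big)\Big).
\]
\item[(iii)] If $b^4=1$, then $A_b=2\sqrt2\,\pi b^3$ and
\[
V_{g,n}(c;P)=A_b^{-\chi}\,\Gamma(\chi-\tfrac13)
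\Big(\frac{\Pi_b}{2\pi\,(18\pi^2)^{1/3}\,\Gamma(2/3)}+o(1)\Big).
\]
\end{itemize}
\end{theorem}

\begin{proof}
In the three cases of Proposition \ref{prop:adm}, the pair $(r,\Theta)$ is
$(2,\frac12)$, $(2,1)$ and $(3,\frac23)$ respectively. Hence Corollary
\ref{cor:asym} applies. In each case, the only value of $\mu_a^{-1/r}$ with
positive real part is the principal one. The points $a$ and $-a$ give equal
contributions, because $\chi\equiv n \pmod 2$. By \eqref{VI} and \eqref{values},
\[
(\sqrt2\,b)^3\cdot2\varphi_\beta(\pi)=A_b,\qquad
(\sqrt2\,b)^n\prod_i2f_i(\pi)=\Pi_b,
\]
and at the point $\pi/\beta$ the same expressions are equal to $A_{1/b}$ and
$\Pi_{1/b}$. The constant attached to the pair $\pm\pi$ is
$\big(2\pi r\,\Gamma(1-1/r)\,\mu_\pi^{1/r}\big)^{-1}$. It is equal to
$\big(2^{3/2}\pi^{5/2}\sqrt{1-b^4}\big)^{-1}$ if $r=2$, and to
$\big(2\pi(18\pi^2)^{1/3}\Gamma(2/3)\big)^{-1}$ if $r=3$. For the pair
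$\pm\pi/\beta$ in case (ii), we replace $b$ with $1/b$.
\end{proof}

\subsection{Zeros of the quantum volumes}\label{ssec:zeros}

Put $N:=3g-3+n$. The polynomial $V_{g,n}(c;0)$ has degree $N$, since
$\int_{\Mb_{g,n}}\kappa_1^N>0$. Let $c_1,\dots,c_N$ be its zeros, and let
$\nu_g:=\frac1N\sum_i\delta_{c_i}$.

\begin{theorem}\label{thm:zeros}
Fix $n\geq0$. Every neighbourhood of $[1,25]$ in $\CC$ contains $c_1,\dots,c_N$ for
all sufficiently large $g$. The measures $\nu_g$ converge weakly to the image of
\[
\frac1\pi\Big(1-\frac43\sum_{k\geq1}\big(\zeta(2k)-1\big)\cos2k\vartheta\Big)
\,d\vartheta,\qquad0\leq\vartheta\leq\pi,
\]
under the map $\vartheta\mapsto13+12\cos\vartheta$.
\end{theorem}

\begin{proof}
Consider the polynomial $Z_g(\beta):=I_{g,n}(\varphi_\beta;w,\dots,w)$. By
\eqref{VI}, it is equal to $(2\beta)^NV_{g,n}(c;0)$ for $\beta\neq0$. Writing
$c_i=13+6(\beta_i+\beta_i^{-1})$, we get
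\[
Z_g(\beta)=Z_g(0)\prod_{i=1}^N(1-\beta_i\beta)(1-\beta_i^{-1}\beta).
\]
Proposition \ref{prop:adm} (i) includes $\beta=0$. Therefore Corollary
\ref{cor:asym} gives
\begin{equation}\label{limit}
\lim_{g\to\infty}\frac{(2\varphi_\beta(\pi))^\chi}{\Gamma(\chi-\frac12)}\,Z_g(\beta)
=\frac{(2\pi)^n}{2^{3/2}\pi^{5/2}\sqrt{1-\beta^2}},
\end{equation}
uniformly on every disc $|\beta|\leq1-\varepsilon$. The limit has no zeros, so for
large $g$ neither has $Z_g$ on this disc. This proves the first statement. It
also shows that the sequence $\nu_g$ is tight and that its limit points are
supported on $[1,25]$.

Let $T_j$ be the Chebyshev polynomials. Near $\beta=0$ we have
\[
\frac1N\log\frac{Z_g(\beta)}{Z_g(0)}
=-\sum_{j\geq1}\frac{2\beta^j}j\int T_j\Big(\frac{c-13}{12}\Big)\,d\nu_g(c).
\]
Since $\chi/N\to2/3$, formulas \eqref{limit} and \eqref{values} show that the left
hand side converges uniformly near $0$ to
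\[
-\frac23\sum_{m\geq2}\log\Big(1-\frac{\beta^2}{m^2}\Big)
=\frac23\sum_{k\geq1}\frac{\zeta(2k)-1}{k}\,\beta^{2k}.
\]
Hence, for every limit point $\nu$, the integral $\int\cos j\vartheta\,d\nu$ is $0$
if $j$ is odd, and it is $-\frac23(\zeta(2k)-1)$ if $j=2k>0$. These Fourier
coefficients determine $\nu$, and they are those of the measure in the statement.
\end{proof}

\begin{remark}
The point $\beta=0$ gives a check on our constants. There
$Z_g(0)=\int_{\Mb_{g,n}}e^{\kappa_1/2}$, and \eqref{limit} becomes
$\int_{\Mb_{g,n}}e^{2\pi^2\kappa_1}\sim(\chi-1)!\,(4\pi^2)^{\chi-1}/\sqrt{\pi g}$.
This agrees with \cite{MZ} and with the constant predicted in \cite{Z}.
\end{remark}

\end{document}
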